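# Eigenvectors under Wigner noise: the exact stability criterion and a dimension-free local law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any Hermitian matrix and $W$ a subgaussian Wigner matrix with unit off-diagonal variance. We show that the stability of the $k$-th eigenvector of $A$ under the perturbation $W$ is governed by the single number $S_k=\sum_{j\ne k}(\lambda_k-\lambda_j)^{-2}$. The mean squared sine of the rotation angle is comparable to $\min(1,S_k)$. Whenever the gap at $\lambda_k$ diverges, however slowly, the squared overlap is $(1-S_k)_++o(1)$. When $S_k$ is below a small constant, the coefficients of the perturbed eigenvector are subgaussian on the Rayleigh–Schrödinger scale $1/|\lambda_k-\lambda_j|$. No constant depends on the dimension, rank, norm or eigenbasis of $A$. The main tool is a local law for $A+W$ with no assumption on $A$ and no logarithmic or $n^\varepsilon$ loss.

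## 1. Introduction

### 1.1 Setting

Let $n\ge2$ and $H=A+W$, where $A$ is a deterministic $n\times n$ matrix and $W=\sum_e\xi_eV_e$. The $\xi_e$ are independent centered real variables with variances $\sigma_e^2$ and $\mathbb E\exp(\xi_e^2/\kappa^2)\le2$.

* **Real case** ($\vartheta=1$). $A$ is real symmetric. The $V_e$ are the matrices $\mathbf e_a\mathbf e_a^*$ and $\mathbf e_a\mathbf e_b^*+\mathbf e_b\mathbf e_a^*$, $a<b$. The off-diagonal $\xi_e$ have variance $1$.
* **Complex case** ($\vartheta=0$). $A$ is Hermitian. We also include $i(\mathbf e_a\mathbf e_b^*-\mathbf e_b\mathbf e_a^*)$, $a<b$. The off-diagonal $\xi_e$ have variance $1/2$.

Constants $c,C>0$, and those implicit in $\lesssim$, depend only on $\kappa$ unless stated otherwise. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm, $\|\cdot\|_F$ for the Frobenius norm, and $X_{xx'}=\langle x,Xx'\rangle$.

Let $(\lambda_j,u_j)$ and $(\tilde\lambda_j,v_j)$ be the eigenvalues, in decreasing order, and orthonormal eigenvectors of $A$ and $H$. The eigenvectors are real in the real case. For a simple eigenvalue $\lambda_k$ put
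$$\delta_k=\min_{j\ne k}|\lambda_k-\lambda_j|,\qquad S_k=\sum_{j\ne k}\frac1{(\lambda_k-\lambda_j)^2},\qquad \gamma_k=\lambda_k+\sum_{j\ne k}\frac1{\lambda_k-\lambda_j}.$$

### 1.2 Results

**Theorem 1.** *Let $\lambda_k$ be a simple eigenvalue of $A$.*

**(a) Rayleigh–Schrödinger bounds.** *If $S_k\le c$, then for every unit vector $x$ and every $r>0$,*
$$\mathbb P\big(|\tilde\lambda_k-\gamma_k|>r\big)+\mathbb P\big(|\langle x,(A-\lambda_k)v_k\rangle|>r\big)\le Ce^{-cr^2}.$$
*In particular, $(\lambda_k-\lambda_j)\langle u_j,v_k\rangle$ is subgaussian, uniformly in $j$.*

**(b) Optimal $\sin\theta$ theorem.** *With no condition on $S_k$, for every $r>0$,*
$$\mathbb P\Big(\sin\angle(v_k,u_k)>C\big(\sqrt{S_k}+r/\delta_k\big)\Big)\le e^{-r^2}.$$
*If the diagonal entries of $W$ have variance at least $\kappa^{-2}$, then*
$$c\min(1,S_k)\le\mathbb E\min_i\sin^2\angle(v_i,u_k)\le\mathbb E\sin^2\angle(v_k,u_k)\le C\min(1,S_k).$$
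*In that case $\angle(v_k,u_k)\to0$ in probability if and only if $S_k\to0$.*

**(c) Sharp threshold.** *Along any sequence $(n,A,W,k)$ with $\kappa$ fixed and $\delta_k\to\infty$,*
$$|\langle u_k,v_k\rangle|^2-(1-S_k)_+\to0\quad\text{in probability}.$$
*If moreover $\liminf S_k\ge1$, then $\max_i|\langle u_k,v_i\rangle|\to0$ in probability.*

The next two theorems need no gap at all. Define
$$M(\omega)=(A-\omega)^{-1},\quad m(\omega)=\operatorname{tr}M(\omega),\quad S(\omega)=\sum_j|\lambda_j-\omega|^{-2},\quad \Phi(\omega)=\omega-m(\omega).$$
Biane [Bi] proved that $\Phi$ maps $\{\omega\in\mathbb C_+:S(\omega)<1\}$ conformally onto the upper half-plane $\mathbb C_+$, and that its inverse $\omega(z)$ extends continuously to $\mathbb R$. By Fatou's lemma, $S(\omega(E))\le1$ for real $E$.

**Theorem 2.** *For every $A$, every vector $x$ and every $p\ge\log n$, with probability at least $1-e^{-p}$,*
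$$|\langle x,v_i\rangle|\le C\sqrt p\,\big\|(A-\omega(\tilde\lambda_i))^{-1}x\big\|\quad\text{for all }i,$$
$$|\langle x,(A-\lambda_1)v_1\rangle|\le C\sqrt p\,\|x\|.$$

For $z\in\mathbb C_+$ write $G=(H-z)^{-1}$, $\omega=\omega(z)$, $M=M(\omega)$, and
$$\eta=\operatorname{Im}z,\qquad y=\operatorname{Im}\omega,\qquad K=K(z)=\eta y,\qquad \mu_x^2=\operatorname{Im}M_{xx}=y\|Mx\|^2 .$$
Note that $K=\eta^2+\eta\operatorname{Im}m$. The second term is the predicted smoothed count of eigenvalues within $\eta$ of $\operatorname{Re}z$.

**Theorem 3 (dimension-free local law).** *For every $A$, every $z\in\mathbb C_+$, all vectors $x,x'$ and all $p\ge1$,*
$$\|(G-M)_{xx'}\|_p\le C\Big(\sqrt{p/K}+(p/K)^2\Big)\mu_x\mu_{x'}.\tag{1.1}$$
*For $1\le p\le cK$,*
$$\mathbb P\big(|\operatorname{tr}(G-M)|>C\sqrt p/\eta\big)\le e^{-p}.\tag{1.2}$$

### 1.3 Previous results and what is new

**Perturbation bounds.** The Davis–Kahan theorem [DK] gives $\sin\angle(v_k,u_k)\lesssim\|W\|/\delta_k$, where $\|W\|\asymp\sqrt n$.

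Zhong [Zh] proved $|\langle u_j,v_1\rangle|\lesssim\sqrt{\log n}/(\lambda_1-\lambda_j)$ for noise that is independent in the eigenbasis of $A$. His hypothesis forces both $S_1\lesssim1/\log n$ and $\gamma_1-\lambda_1\lesssim\delta_1/\log n$. He asked for the optimal hypothesis, and whether the logarithm can be removed for fixed $j$. For Wigner noise we answer both questions. By Theorem 2 his bound needs no hypothesis on $A$. Theorem 1 gives the exact condition for consistency and removes the logarithm, also for interior eigenvectors.

For signals of rank $r$, after [Vu, OVW1], O'Rourke, Vu and Wang [OVW2] obtained the bound $r\sqrt{\log n}/\delta_1+\sqrt n/\lambda_1$. Their result concerns singular vectors under Gaussian noise and assumes $\delta_1\gtrsim r^2\sqrt{\log n}$. See [TV, LWW] for later developments. In our Hermitian setting, Theorem 1(b) gives $\sqrt r/\delta_1+\sqrt n/|\lambda_1|$ with no condition, and it gives the correct order at every rank.

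**Phase transition.** Theorem 1(c) is a transition of the type found in [BBP]. It was known for finite rank [BN], and for spikes at distance of order $\sqrt n$ from a convergent bulk [Ca]. Here $A$ is arbitrary and the gap only has to be large compared with one entry of $W$.

**Local laws.** The best previous result for arbitrary $A$ is due to Cipolloni, Erdős and Henheik [CEH], following Benigni [Be] for regular spectra. For $\|A\|\le n^{O(1)}$ and $\eta\operatorname{Im}m\ge n^\varepsilon$, they prove the bounds of Theorem 3 with $n^\varepsilon$ in place of $\sqrt p$. They deduce an eigenvector profile bound with the same loss. They allow heavier tails than we do, and also treat general observables.

Removing the loss is essential for Theorem 1. For example, if $\lambda_j=-j\delta$ with $\delta\ge1$, Theorem 1 says that each eigenvector rotates by order $1/\delta$, uniformly in $n$. An estimate that loses $n^\varepsilon$ cannot show this when $\delta=n^{o(1)}$.

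For $A=0$, Theorem 2 recovers the optimal order $\sqrt{\log n/n}$ of isotropic delocalization [BL]. In that case (1.2) is a Wigner analogue of the subgaussian local law for $\beta$-ensembles [BMP]. A logarithm-free law for Wigner matrices with weaker tails is in [CMS].

**Scope.** We treat individual eigenvectors and equal off-diagonal variances. Zhong allows unequal variances, but Theorem 1 is false in that generality: the examples in [Zh, Theorem 2.3] include cases with $S_1\to0$ and $v_1\perp u_1$.

### 1.4 Method

We follow the resolvent along characteristics, as in [Pa, HL, SW, CEH], but apply this directly to $A+\sqrt t\,W$, with no comparison to a Gaussian ensemble. Stein's exchangeable pairs [St] give a substitute for Itô's formula that preserves subgaussian tails (Proposition 6). We close the estimates by a downward induction on the moment order. A related trade between moments and scales appears in [CMS]. Eigenvalue indices are identified by opening a gap, as in [BS, CDFF].

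Besides Biane's theorem, we use the quadratic form inequality of [HKZ], stated in Section 7, and the standard bound [Ve, §4.4]
$$\mathbb P\big(\|W\|>C(\sqrt n+r)\big)\le e^{-r^2}.\tag{1.3}$$

## 2. Deterministic facts

Write $\mu_a=\mu_{\mathbf e_a}$ and $S=S(\omega)$. For $z\in\mathbb C_+$,
$$\eta=y(1-S),\quad\|M\|_F\le1,\quad|m|\le\sqrt n,\quad\|M\|\le\frac1y,\quad\mu_a^2\le\frac1y,\quad\sum_a\mu_a^2=yS\le y.\tag{2.1}$$
In particular $y^2\ge K$. We use the Ward identity $\|Gx\|^2=\|G^*x\|^2=\operatorname{Im}G_{xx}/\eta$ throughout.

**Lemma 4.**

(i) *If $z,z'\in\mathbb C_+\cup\mathbb R$ and $S(\omega(z))<1$, then $|\omega(z')-\omega(z)|\le2|z'-z|/(1-S(\omega(z)))$.*

(ii) *For $\ell\ge1$, $K(E+i\ell\eta)\ge\ell K(E+i\eta)$.*

(iii) *If $\ell\ge1$ and $|(G-M)_{xx}|\le\mu_x^2$ at $E+i\ell\eta$, then $|(G-M)_{xx}|\le3\ell^2\mu_x^2$ at $E+i\eta$.*

*Proof.* (i) With $\omega'=\omega(z')$, we have $z-z'=(\omega-\omega')(1-\operatorname{tr}M(\omega)M(\omega'))$. The trace has modulus at most $\sqrt{S(\omega)}$.

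(ii) We have $\partial_\eta y=\operatorname{Re}(1-\operatorname{tr}M^2)^{-1}>0$.

(iii) Both $G_{xx}$ and $M(\omega(z))_{xx}$ are Stieltjes transforms of positive measures of mass $\|x\|^2$. For the latter, this holds because it maps $\mathbb C_+$ to itself and $|\omega-z|\le\sqrt n$. For such a transform $g$, with $z=E+i\eta$ and $z'=E+i\ell\eta$, comparing integrands gives
$$|g(z)-g(z')|\le(\ell-1)\operatorname{Im}g(z'),\qquad\operatorname{Im}g(z')\le\ell\operatorname{Im}g(z).$$
The claim follows from the triangle inequality. ∎

## 3. A differential inequality along characteristics

We will prove the following statement by downward induction on $q$.

> **H($q$).** For every $A$, every $x$, and every $z$ with $\varepsilon_0K\ge q$,
> $$\|(G-M)_{xx}\|_q\le\Lambda\big(q/(\varepsilon_0K)\big)^{1/2}\mu_x^2 .$$

Here $\Lambda\ge1$ is a numerical constant, specified in Section 4.3. After it we choose $Q$ large, then $\varepsilon_0$ small, then $p_0$ large, all depending only on $\kappa$. Until the end of Section 4.2, implicit constants do not depend on $Q,\varepsilon_0,p_0$, and we assume
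$$p\ge p_0,\qquad \mathrm H(q)\text{ holds for all }q\ge2p,\qquad\varepsilon_0K(z)\ge50p.\tag{A}$$

### 3.1 The flow

Keep $\omega=\omega(z)$ fixed, and with it $M,m,S,y$. For $t\in[0,1]$ put
$$z_t=\omega-tm,\quad\eta_t=\operatorname{Im}z_t=y(1-tS),\quad K_t=y\eta_t\ge K,\quad q_t=\varepsilon_0K_t,$$
$$G=G_t=(A+\sqrt t\,W-z_t)^{-1}.$$
Then $G_0=M$ and $z_1=z$. Since $\eta_t=(1-t)y+t\eta\ge\frac12((1-t)y+\eta)$,
$$\int_0^1\frac{dt}{\eta_t^2}\lesssim\frac1K,\qquad\int_0^1\frac{y^{1/2}}{\eta_t^{3/2}}\,dt\lesssim\frac1{\sqrt K},\qquad\int_0^1\Big(\frac y{\eta_t}\Big)^{1/2}dt\lesssim1.\tag{3.1}$$

The model at time $t$ is a rescaling of $A/\sqrt t+W$ at the point $z_t/\sqrt t$, whose $K$-parameter is $K_t/t\ge K_t$. So H($q_t$) and polarization give $\|(G-M)_{xx'}\|_{q_t}\lesssim\mu_x\mu_{x'}$. Together with (2.1), this yields
$$\|G_{ab}\|_{q_t}\lesssim|M_{ab}|+\mu_a\mu_b\lesssim1/y,\qquad\|\operatorname{Im}G_{xx}\|_{q_t}\lesssim\mu_x^2,\tag{3.2}$$
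$$\sum_a\|G_{aa}\|_{q_t}^2\lesssim1,\qquad\sum_{a,b}\|G_{ab}\|_{q_t}^4\lesssim1,\qquad\sum_{a,b}\|G_{ab}\|_{q_t}^2\lesssim y^2.\tag{3.3}$$

Let $B=I$, or $B=xx^*$ with $\mu_x=1$. For deterministic $C^1$ functions $\psi,\chi:[0,1]\to\mathbb C$, set
$$Y=\psi_t\operatorname{tr}(BG)-\chi_t,\qquad N=\psi_t\,GBG.$$
If $B=I$, put $\nu=|\psi_t|/\eta_t$ and $h_a=\mu_a$. If $B=xx^*$, put $\nu=|\psi_t|$ and $h_a=\mu_a+|M_{ax}|+|M_{xa}|$. In both cases
$$\|N_{ab}\|_{q_t/2}\lesssim\nu h_ah_b,\qquad h_a^2\lesssim1/y,\qquad\sum_ah_a^2\lesssim y.\tag{3.4}$$
For $B=I$ this uses $|(G^2)_{ab}|\le\|G\mathbf e_a\|\|G\mathbf e_b\|$ and the Ward identity.

Our test function is
$$F=e^{pf(Y)},\qquad f(Y)=\frac{4|Y|^2}{1+|Y|^2}.$$
Write $Df$ and $DF$ for real differentials on $\mathbb C$. Then $1\le F\le e^{4p}$, $\|DF\|\lesssim pF$ and $\|D^2F\|\lesssim p^2F$. Set $\mathbb E_F[X]=\mathbb E[FX]/\mathbb EF$. Hölder's inequality gives
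$$\mathbb E_F|X|\le e^4\|X\|_p.\tag{3.5}$$
If $Y=0$ at $t=0$, then Markov's inequality gives
$$\int_0^1\frac1p\frac d{dt}\log\mathbb EF\,dt\le1\quad\Longrightarrow\quad\mathbb P\big(|Y|\ge1\text{ at }t=1\big)\le e^{-p}.\tag{3.6}$$

### 3.2 Changing one entry

Fix $e$, supported on $\{a,b\}$, possibly with $a=b$, and write $V=V_e$. For any quantity $X$, let $X(w)$ be its value after adding $wV$ to $A+\sqrt t\,W$. Let $Y_j(w)=\partial_w^jY(w)$ and $Y_j=Y_j(0)$. Let $\mathbf g,\mathbf n$ be the $\{a,b\}$ blocks of $G,N$. Define
$$\alpha=|N_{ab}|+|N_{ba}|,\quad\beta=|N_{aa}G_{bb}|+|N_{bb}G_{aa}|,\quad\gamma=|G_{ab}|+|G_{ba}|,\quad\rho=|G_{aa}G_{bb}|,$$
$$\tau=\alpha(\rho+\gamma^2)+\beta(\gamma+\rho),\qquad T=T_e=p^2(\alpha+\beta)^2+p\tau.$$
Since $Y_1=-\operatorname{tr}NV$, $Y_2=2\operatorname{tr}NVGV$ and $Y_3=-6\operatorname{tr}NVGVGV$,
$$|Y_1|\le\alpha,\qquad|Y_2|\lesssim\beta+\alpha\gamma,\qquad|Y_3|\lesssim\tau.\tag{3.7}$$

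**Lemma 5.** *If $\Gamma\ge\max(1,|w|,\|\mathbf g\|,\|\mathbf g(w)\|)$, then $T(w)\lesssim\Gamma^CT$.*

*Proof.* Write $\preceq$ for inequality up to a factor $C\Gamma^C$. The resolvent identity gives
$$\mathbf g(w)=\mathbf g\,(1-wV\mathbf g(w)),\qquad\mathbf n(w)=(1-w\mathbf g(w)V)\,\mathbf n\,(1-wV\mathbf g(w)).\tag{3.8}$$
This settles the case $a=b$.

Let $a\ne b$. The blocks $\mathbf g,\mathbf g(w)$ have positive definite imaginary part, so they are invertible. The matrix $\mathbf g(w)^{-1}=\mathbf g^{-1}+wV$ has the same diagonal as $\mathbf g^{-1}$. By Cramer's rule, $G_{aa}(w)=G_{aa}\det(1-wV\mathbf g(w))$. Hence $|G_{aa}(w)|\preceq|G_{aa}|$, and likewise for $b$.

Multiplying out (3.8) now gives
$$\gamma(w)\preceq\gamma+\rho,\qquad\alpha(w)\preceq\alpha+\beta,\qquad|N_{aa}(w)|\preceq|N_{aa}|+\alpha|G_{aa}|+|N_{bb}||G_{aa}|^2.$$
Also $\rho(w)\preceq\rho$ and $\gamma,\rho\preceq1$. It follows that $\beta(w)\preceq\beta+\alpha\rho$, and then that $\tau(w)\preceq\tau$. ∎

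### 3.3 The differential inequality

**Proposition 6.** *Assume (A) and $\nu\le y/(Q\sqrt p)$. Then for $0<t\le1$,*
$$\frac1p\frac d{dt}\log\mathbb EF\le\mathbb E_F\big[Df(Y)[\mathcal D]\big]+C\big(p\,\mathfrak a^2+\mathfrak a+\mathfrak b\big),$$
*where*
$$\mathcal D=\dot\psi_t\operatorname{tr}BG-\dot\chi_t+(\operatorname{tr}G-m)\operatorname{tr}N+\vartheta\operatorname{tr}NG,$$
$$\mathfrak a=\big\|\,\|N\|_F\big\|_{4p}+\frac\nu{\eta_t},\qquad\mathfrak b=\Big\|\sum_a|N_{aa}|\,\|G\mathbf e_a\|\Big\|_{2p}.$$

*Proof.* **Step 1: an exact identity.** Since $\dot z_t=-m$,
$$\frac d{dt}\mathbb EF=\mathbb E\,DF(Y)\big[\dot\psi_t\operatorname{tr}BG-\dot\chi_t-m\operatorname{tr}N\big]+\frac1{2\sqrt t}\sum_e\mathbb E\,\xi_eDF(Y)[Y_1].$$
Fix $e$. Let $\xi=\xi_e$, and let $\xi'$ be an independent copy. Primes denote quantities with $\xi$ replaced by $\xi'$. Put $L=DF(Y)[Y_2]$ and
$$I_e=(\xi-\xi')\Big\{t^{-1/2}\big(DF(Y)[Y_1]-DF(Y')[Y_1']\big)+\xi'L-\xi L'\Big\}.$$
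Then $I_e$ is symmetric in $(\xi,\xi')$, and
$$\mathbb EI_e=2t^{-1/2}\,\mathbb E\,\xi DF(Y)[Y_1]-2\sigma_e^2\,\mathbb EL.$$
The variance assumptions, and $G^{\mathsf T}=G$ in the real case, give
$$\frac12\sum_e\sigma_e^2Y_2=\operatorname{tr}G\operatorname{tr}N+\vartheta\operatorname{tr}NG+O\Big(\sum_a|N_{aa}G_{aa}|\Big).$$
By (3.3), the last term is $O(\mathfrak a)$ in $L^p$. By (3.5), it remains to prove
$$\sum_e\mathbb E|I_e|\lesssim(p^2\mathfrak a^2+p\,\mathfrak a+p\,\mathfrak b)\,\mathbb EF.\tag{3.9}$$

**Step 2: pointwise bounds.** By symmetry we may restrict to $\{|Y'|\le|Y|\}$, at the cost of a factor 2. On this event $e^{pf}\le F$ along the segment from $Y$ to $Y'$. Hence
$$\|DF(Y)-DF(Y')\|\lesssim pF\min(1,p|Y-Y'|).$$
The expression in braces in $I_e$ equals
$$DF(Y)\Big[\frac{Y_1-Y_1'}{\sqrt t}-(\xi-\xi')Y_2+\xi(Y_2-Y_2')\Big]+\big(DF(Y)-DF(Y')\big)\Big[\frac{Y_1'}{\sqrt t}+\xi Y_2'\Big].$$
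Let $s=1+|\xi|+|\xi'|$ and $Y_j^*=\sup_{|w|\le\sqrt t s}|Y_j(w)|$. Taylor's formula gives
$$|I_e|\lesssim F\Big\{s^3pY_3^*+\big(t^{-1/2}spY_1^*+s^2pY_2^*\big)\min\big(1,\sqrt t\,spY_1^*\big)\Big\}.\tag{3.10}$$

For $|w|\le s$, Lemma 5 applies with $\Gamma=2s(1+y\|\mathbf g\|)$. Indeed, if $s\|\mathbf g\|\le1/2$ then $\|\mathbf g(w)\|\le1$. Otherwise $\|\mathbf g(w)\|\le1/\eta_t\le y\le\Gamma$. Taking the second entry of the minimum in (3.10) and using (3.7), we get
$$|I_e|\lesssim s^C(1+y\|\mathbf g\|)^C\,FT.\tag{3.11}$$

**Step 3: the exceptional event.** For a large constant $C_1$ depending only on $\kappa$, let
$$\mathcal G_e=\big\{\|\mathbf g\|\le C_1/y,\ \ \|\mathbf n\|\le C_1\nu/y,\ \ s\le y/(4C_1)\big\}.$$
By (3.2), (3.4) and Markov's inequality, the first two conditions fail with probability $\lesssim e^{-q_t}$. The third fails with probability $\lesssim e^{-cy^2}\le e^{-q_t}$, because $y^2\ge K_t$ and $\varepsilon_0$ is small.

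By (3.3), (3.4) and Cauchy–Schwarz,
$$\sum_e\|T_e\|_4\lesssim(p\nu y)^2+p\nu y\le K_t^2(p^2\mathfrak a^2+p\,\mathfrak a).$$
The prefactor in (3.11) is bounded in $L^4$. So by Hölder's inequality, the events $\mathcal G_e^c$ contribute to (3.9) at most
$$Ce^{4p-q_t/2}K_t^2\,(p^2\mathfrak a^2+p\,\mathfrak a).$$
Here $e^{4p-q_t/2}K_t^2\le1$, since $q_t=\varepsilon_0K_t\ge50p$ and $p_0$ is large.

**Step 4: the good event.** On $\mathcal G_e$, (3.11) reads $|I_e|\lesssim s^CFT$. For $|w|\le2s$, (3.8) gives $\|\mathbf g(w)\|\le2\|\mathbf g\|$ and $\|\mathbf n(w)\|\le4\|\mathbf n\|$. Therefore
$$p|Y_2(w)|+sp|Y_3(w)|\lesssim p\nu/y^2\le1/Q.\tag{3.12}$$
Put $\ell=p|Y_1|$, so that $\ell^2\le T$. Let $R\ge1$ be a large constant depending only on $\kappa$. We split $\mathcal G_e$ into three parts.

*Case 1: $|\xi|\le R$.* Then $|I_e|\lesssim(1+|\xi'|)^CFT$.

*Case 2: $R<|\xi|\le R\sqrt t\,\ell$.* Then $\sqrt t\,\ell>1$ and $s\lesssim\sqrt t\,\ell(1+|\xi'|)$. The first entry of the minimum in (3.10), together with (3.12), gives
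$$|I_e|\lesssim F\big(s^2+s\ell/\sqrt t\big)\lesssim(1+|\xi'|)^2FT.$$

Since $\xi'$ is independent of $FT$, these two cases contribute $O(\mathbb E[FT])$.

*Case 3: $|\xi|>R\max(1,\sqrt t\,\ell)$.* Let $\xi''$ be a further independent copy, and let double primes denote replacement of $\xi$ by $\xi''$. The event $|\xi''|\le R$ is independent of the other variables and has probability at least $1/2$. On it, (3.12) gives
$$|\log F-\log F''|\lesssim p|Y-Y''|\lesssim\sqrt t\,\ell|\xi|+\xi^2/Q\le(R^{-1}+Q^{-1})\xi^2.$$
So $F\le e^{\xi^2/(2\kappa^2)}F''$ when $R$ and $Q$ are large. Lemma 5, applied from the resampled matrix, gives $T\lesssim s^CT''$. Now $F''T''$ is independent of $(\xi,\xi')$ and has the law of $FT$. This case therefore contributes at most
$$C\,\mathbb E\big[s^Ce^{\xi^2/(2\kappa^2)}\big]\,\mathbb E[FT]\lesssim\mathbb E[FT].$$

**Step 5: summation.** Let $g^2=\sum_a|G_{aa}|^2$. By Cauchy–Schwarz,
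$$\sum_e(\alpha+\beta)^2\lesssim(1+g^2)\|N\|_F^2,$$
$$\sum_e\tau\lesssim\Big(g^2+g^3+\Big(\sum_{a,b}|G_{ab}|^4\Big)^{1/2}\Big)\|N\|_F+g\sum_a|N_{aa}|\,\|G\mathbf e_a\|.$$
By (3.3) and Hölder's inequality, $\|\sum_eT_e\|_p\lesssim p^2\mathfrak a^2+p\,\mathfrak a+p\,\mathfrak b$. Now (3.5) gives (3.9). ∎

## 4. Proof of Theorem 3

### 4.1 The trace

We show that (A) implies
$$\mathbb P\big(|\operatorname{tr}G_1-m|>C_Q\sqrt p/\eta\big)\le e^{-p},\tag{4.1}$$
where $C_Q$ depends only on $Q$ and $\kappa$.

**Deterministic quantities.** Let $m'=\operatorname{tr}M^2$, $m''=2\operatorname{tr}M^3$, $J=J_t=1-tm'$ and $k_t=|J_t|/\eta_t$. Since $|m'|\le S$,
$$\frac{\dot k_t}{k_t}=\frac S{1-tS}-\operatorname{Re}\frac{m'}{1-tm'}\ge0.\tag{4.2}$$
Hence $1/y=k_0\le k_t\le k_1$. We also claim that
$$ty|m''|\le4|J_t|.\tag{4.3}$$
To see this, let $r_j=(\lambda_j-\omega)^{-1}$ and $U=\sum_j(\operatorname{Im}r_j)^2$. From $y|r_j|^2=\operatorname{Im}r_j$ we get $yr_j^3=r_j\operatorname{Im}r_j+2iyr_j^2\operatorname{Im}r_j$. Summing gives $y|m''|\le|\operatorname{Im}m'|+6U$. Since $\operatorname{Re}J=1-tS+2tU$ and $\operatorname{Im}J=-t\operatorname{Im}m'$, (4.3) follows.

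**The fluctuation.** Let $\omega_t(\cdot)$ be the inverse of $\omega\mapsto\omega-tm(\omega)$ given by Biane's theorem after rescaling. Put
$$\Delta(\zeta)=\operatorname{tr}(A+\sqrt t\,W-\zeta)^{-1}-m(\omega_t(\zeta)).$$
Evaluate $\Delta,\Delta',\Delta''$ at $z_t$, and set $\mathcal E=|\Delta|/\eta_t+|\Delta'|+\eta_t|\Delta''|$. Then
$$\operatorname{tr}G=m+\Delta,\qquad\operatorname{tr}G^2=\frac{m'}J+\Delta',\qquad\operatorname{tr}G^3=\frac{m''}{2J^3}+\frac{\Delta''}2.\tag{4.4}$$

On the circle $|\zeta-z_t|=\eta_t/2$, Harnack's inequality shows that $\operatorname{Im}\omega_t$ and $\operatorname{Im}m(\omega_t)$ are within a factor 3 of their values at the center. In particular, the $K$-parameter there is at least $K_t/6$. Summing H($2p$) over a basis and using Cauchy's formula gives
$$\|\mathcal E\|_{2p}\lesssim\varrho_t:=\Big(\frac K{K_t}\Big)^{1/2}\frac y{\eta_t}.\tag{4.5}$$
By (3.1), $\int_0^1\varrho_t\,dt\lesssim1$.

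The spectral theorem, (4.2) and (4.4) give
$$2\eta_t^2\|G^2\|_F^2=\frac{\operatorname{Im}\operatorname{tr}G}{\eta_t}-\operatorname{Re}\operatorname{tr}G^2\le\frac{\dot k_t}{k_t}+\mathcal E.\tag{4.6}$$
This will make the main quadratic term a total derivative, so no logarithm appears.

**Application of Proposition 6.** Take $B=I$ and
$$Y=\frac{\exp(-Q\int_0^t\varrho)}{Q\sqrt p\,k_1}\,Z,\qquad Z=J(\operatorname{tr}G-m)-\frac{\vartheta tm''}{2J}.$$
Then $Y=0$ at $t=0$, and $\nu\le k_t/(Q\sqrt p\,k_1)\le1/(Q\sqrt p)$.

By (4.4) and $\frac d{dt}(t/J)=J^{-2}$, the expression $\mathcal D$ formed from $Z$ is $J\Delta\Delta'+\vartheta J\Delta''/2$. By (4.3), $|J\Delta-Z|\le2/y\le2k_1$. Also $|J|\le k_1\eta_t$. So for $Y$ we have
$$\mathcal D=(\Delta'-Q\varrho_t)Y+O(\mathcal E/Q).$$
For complex $\zeta$ we have $Df(Y)[\zeta Y]\le2(\operatorname{Re}\zeta)_+$. Moreover $(\mathcal E-Q\varrho_t)_+\le\mathcal E^2/(Q\varrho_t)$. Thus (3.5) and (4.5) give
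$$\mathbb E_F\big[Df(Y)[\mathcal D]\big]\le C\varrho_t/Q.$$
By (4.6), and by (3.2) with the Ward identity,
$$p\,\mathfrak a^2\lesssim\frac1{Q^2}\Big(\frac{k_t\dot k_t}{k_1^2}+\varrho_t+\frac1{\eta_t^2}\Big),\qquad\mathfrak b\lesssim\frac{|\psi_t|}{\eta_t^{3/2}}\sum_a\mu_a^3\le\frac1Q\Big(\frac y{\eta_t}\Big)^{1/2}.$$
Hence $\int_0^1(p\,\mathfrak a^2+\mathfrak a+\mathfrak b)\,dt\lesssim1/Q$.

For large $Q$, (3.6) applies. With probability at least $1-e^{-p}$,
$$|\operatorname{tr}G_1-m|\le Qe^{CQ}\frac{\sqrt p}\eta+\frac{|m''|}{2|J_1|^2}.$$
The last term is at most $2/\eta$, by (4.3) and $|J_1|\ge\eta/y$. This proves (4.1).

### 4.2 Quadratic forms

Assume (A) and $\varepsilon_0K\ge1000p$. We show that
$$\mathbb P\big(|(G_1-M)_{xx}|>Q\sqrt{p/K}\,\mu_x^2\big)\le e^{-p}.\tag{4.7}$$
Normalize $\mu_x=1$. Take $Y=\psi\,(G-M)_{xx}$ with the constant $\psi=\sqrt K/(Q\sqrt p)\le y/(Q\sqrt p)$.

The matrix $N$ has rank one, and $\|N\|_F=\psi\operatorname{Im}G_{xx}/\eta_t$. Using $\sum_a|N_{aa}|\|G\mathbf e_a\|\le\|N\|_F\|G\|_F$ and (3.2), we get
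$$\mathfrak a\lesssim\frac\psi{\eta_t},\qquad\mathfrak b\lesssim\frac{\psi y^{1/2}}{\eta_t^{3/2}},\qquad|\mathcal D|\le\|N\|_F\Big(|\Delta|+\frac1{\eta_t}\Big),\qquad\|\mathcal D\|_2\lesssim\frac{\psi y}{\eta_t}.$$

Apply (4.1) to the rescaled model at time $t$, with $p'=\varepsilon_0K_t/50\ge20p$ in place of $p$. Since $\varepsilon_0$ is small, it gives $|\Delta|\le\sqrt{K_t}/\eta_t=(y/\eta_t)^{1/2}$ outside an event of probability $e^{-p'}$. Use (3.5) off that event and Cauchy–Schwarz on it:
$$\mathbb E_F|\mathcal D|\lesssim\frac{\psi y^{1/2}}{\eta_t^{3/2}}\Big(1+\sqrt{K_t}\,e^{4p-p'/2}\Big)\lesssim\frac{\psi y^{1/2}}{\eta_t^{3/2}}.$$
The last step holds because $p_0$ is large. By Proposition 6 and (3.1), the integral in (3.6) is at most $C(p\psi^2/K+\psi/\sqrt K)\lesssim1/Q$. This proves (4.7).

### 4.3 Closing the induction

We return to the notation $G=(H-z)^{-1}$.

**Base case.** With $X=W+m$ we have $G-M=-MXM+MXGXM$. Hence
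$$|(G-M)_{xx}|\le\big(\|X\|/y+\|X\|^2/K\big)\mu_x^2.$$
By (1.3) and (2.1), $\|\,\|X\|\,\|_{2q}\lesssim\sqrt q$ for $q\ge n$. So H($q$) holds for all $q\ge n$, provided $\varepsilon_0$ is small.

**Inductive step.** Let $q\ge p_0$, and suppose H($q'$) holds for all $q'\ge2q$. Fix any $z=E+i\eta$ and any $p\ge q$. Put $\ell=1000p/(\varepsilon_0K)$.

If $\ell\le1$, then (4.7) applies at $z$. If $\ell>1$, it applies at $E+i\ell\eta$ by Lemma 4(ii). We may assume $Q\sqrt{\varepsilon_0}\le1$, so Lemma 4(iii) then transfers the bound to $z$. In both cases,
$$\mathbb P\Big(|(G-M)_{xx}|>\big(Q\sqrt{p/K}+3\ell^2\big)\mu_x^2\Big)\le e^{-p}.$$
Integrating this tail bound over $p\ge q$ gives
$$\|(G-M)_{xx}\|_q\le C_0\Big(Q\sqrt{q/K}+\big(q/(\varepsilon_0K)\big)^2\Big)\mu_x^2,\tag{4.8}$$
where $C_0\ge1$ is a numerical constant, independent of all other choices. With $\Lambda=2C_0$, this implies H($q$).

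Thus H($q$) and (4.8) hold for all $q\ge p_0$. Polarization gives (1.1), and (4.1) gives (1.2). The range $1\le p\le p_0$ follows by adjusting constants. ∎

## 5. Proof of Theorem 2

By (1.1) and Markov's inequality,
$$\mathbb P\big(|(G-M)_{xx}|>C\mu_x^2\big)\le e^{-p}\qquad\text{if }1\le p\le2K.\tag{5.1}$$
For $E\in\mathbb R$ and $p\ge1$, let $\eta_p(E)$ be the unique solution of $K(E+i\eta)=p$. Since $y\le\eta+\sqrt n$, we have $\eta_p(E)\ge1/(2\sqrt n)$.

At $z=E+i\eta_p(E)$, with probability at least $1-e^{-p}$,
$$\sum_{i:\,|\tilde\lambda_i-E|\le\eta_p(E)}|\langle x,v_i\rangle|^2\le2\eta\operatorname{Im}G_{xx}\lesssim p\,\|M(\omega(z))x\|^2.\tag{5.2}$$
If $E'$ is real and $|E'-E|\le\eta_p(E)$, Lemma 4(i) gives $|\omega(E')-\omega(z)|\le3y$. So $|\lambda_j-\omega(E')|\le4|\lambda_j-\omega(z)|$ for all $j$, and
$$\|M(\omega(z))x\|\le4\|M(\omega(E'))x\|.\tag{5.3}$$

Now let $p\ge\log n$. By (1.3), with probability at least $1-e^{-p}/2$, the spectrum of $H$ lies within $C(\sqrt n+\sqrt p)$ of the spectrum of $A$. Cover a slightly larger neighborhood by a grid of mesh $1/(2\sqrt n)$. The grid has at most $e^{Cp}$ points.

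At each grid point apply (5.1) and (5.2), with a large multiple of $p$ in place of $p$, to the three vectors $x$, $u_1$ and $(A-\lambda_1)x$. A union bound and (5.3) with $E'=\tilde\lambda_i$ give the first claim.

For the second claim, choose a grid point $E\in[\tilde\lambda_1,\tilde\lambda_1+1/(2\sqrt n)]$. Then $\operatorname{Re}G_{u_1u_1}\le0$. By (5.1), $\operatorname{Re}M_{u_1u_1}\le C\operatorname{Im}M_{u_1u_1}$, which says that $\lambda_1-\operatorname{Re}\omega\le Cy$. It follows that $0\le\lambda_1-\lambda_j\lesssim|\lambda_j-\omega|$ for all $j$. Hence $\|M(A-\lambda_1)x\|\lesssim\|x\|$, and (5.2) finishes the proof. ∎

## 6. Exact separation

Let $\omega_0$ be real with $S(\omega_0)<1$. Put $d=\operatorname{dist}(\omega_0,\operatorname{spec}A)$ and $E=\Phi(\omega_0)$. Then $\omega(E)=\omega_0$ by continuity. We say that *separation holds at $\omega_0$* if
$$\#\{j:\tilde\lambda_j>E\}=\#\{j:\lambda_j>\omega_0\}.$$

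**Proposition 7.** *There is $c_1\in(0,1/2)$, depending only on $\kappa$, with the following properties.*

(i) *If $S(\omega_0)\le c_1$, separation fails with probability at most $Ce^{-c_1d^2}$.*

(ii) *If $S(\omega_0)\le1-\varepsilon$, separation fails with probability at most $C_\varepsilon d^{-2}$.*

*Proof.* **Step 1: no eigenvalue near $E$ in case (i).** For $j\ge0$, let $\Pi_j$ be the spectral projection of $A$ onto $\{2^jd\le|\lambda-\omega_0|<2^{j+1}d\}$, and let $n_j$ be its rank. Put $p_j=4n_j+c_12^jd^2$. Since $d^{-2}\le S(\omega_0)\le c_1$, we have $p_j\ge1$.

Lemma 4(i) gives $\operatorname{Im}\omega(E+i\eta)\le4\eta$. Hence $\eta_{p_j}(E)\ge\sqrt{c_1}\,d/2$.

The unit sphere of the range of $\Pi_j$ has a $\frac12$-net with at most $e^{4n_j}$ points. Apply (5.2) and (5.3) to each of them, with $p=p_j$ and $E'=E$. The total failure probability is at most $\sum_je^{-c_12^jd^2}\lesssim e^{-c_1d^2}$.

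Outside the failure event, any unit eigenvector $v$ with eigenvalue within $\sqrt{c_1}\,d/2$ of $E$ satisfies
$$1=\sum_j\|\Pi_jv\|^2\lesssim\sum_j\frac{p_j}{4^jd^2}\lesssim S(\omega_0)+c_1\le2c_1.$$
This is impossible for small $c_1$. So no such eigenvalue exists.

**Step 2: no eigenvalue near $E$ in case (ii).** Here constants may depend on $\varepsilon$, and we may assume that $d$ is large. Put $h=d^{1/4}$ and $p=3\log d$. Let $z$ be $E+ih$ or $E+2ih$.

By Lemma 4(i), $|\omega(z)-\omega_0|\lesssim h$. Hence
$$S=S(\omega_0)+O(h^{-3}),\qquad\|M\|\lesssim h^{-4},\qquad|m'-S|\le2y\|M\|S\lesssim h^{-3}.$$
In the notation of Sections 3 and 4, we have $y\asymp\eta_t\asymp h$ and $|J_t|\asymp1$, and (A) holds. By (4.2), $\dot k_t/k_t\lesssim h^{-3}$.

On the circle $|\zeta-z_t|=\eta_t/2$, Theorem 3 gives $\|\Delta(\zeta)\|_{4p}\lesssim h$. It also gives $\mathbb P(h|\Delta(\zeta)|>C\sqrt{p'})\le e^{-p'}$ for $1\le p'\le ch^2$. Thus
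$$\|\Delta(\zeta)\|_{2p}\lesssim\sqrt p/h+he^{-ch^2/(4p)}\lesssim\sqrt p/h,$$
and Cauchy's formula gives $\|\mathcal E\|_{2p}\lesssim\sqrt p/h^2$. By (4.6) and (3.2),
$$\big\|\,\|G^2\|_F\big\|_{4p}\lesssim p/h^2,\qquad\big\|\,\|G\|_F\big\|_{4p}\lesssim1.$$

Apply Proposition 6 to $Y=h^{3/2}J_t(\operatorname{tr}G-m)$. This is allowed because $\nu\asymp h^{1/2}$ and $y\asymp h$. Here $\mathcal D=h^{3/2}J_t(\Delta\Delta'+\vartheta\operatorname{tr}G^3)$, and the bounds above give
$$\mathfrak a+\mathfrak b+\|\mathcal D\|_p\lesssim ph^{-1/2}.$$
For large $d$, (3.6) applies. So with probability at least $1-2d^{-3}$, we have $|\operatorname{tr}(G-M)|\lesssim h^{-3/2}$ at both points $z$.

Since $\operatorname{Im}m/\eta=S/(1-S)$, on this event
$$\sum_i\frac{3h^2}{((\tilde\lambda_i-E)^2+h^2)((\tilde\lambda_i-E)^2+4h^2)}=\frac{\operatorname{Im}\operatorname{tr}G(E+ih)}h-\frac{\operatorname{Im}\operatorname{tr}G(E+2ih)}{2h}\lesssim h^{-5/2}.$$
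An eigenvalue within distance $1$ of $E$ would contribute at least $3/(10h^2)$ to the left side. So there is none.

**Step 3: opening the gap.** For $s\ge0$ let $A_s=A+s\operatorname{sgn}(A-\omega_0)$, and let $E_s$ be the corresponding value of $\Phi(\omega_0)$. This deformation replaces $d$ by $d+s$ and decreases $S(\omega_0)$. Also $|\partial_sE_s|\le S(\omega_0)\le1$. So the eigenvalues of $A_s+W-E_s$ are 2-Lipschitz in $s$.

For each realization of $W$, separation holds for all large $s$. It therefore holds at $s=0$ unless one of these eigenvalues vanishes for some $s\ge0$.

In case (i), exclude this by applying Step 1 at the points $s_j$ given by $d+s_j=(1+\sqrt{c_1}/4)^jd$. In case (ii), apply Step 2 at $s_j=j/2$. Summing the failure probabilities over $j\ge0$ proves the proposition. ∎

## 7. Proof of Theorem 1

Write $u=u_k$ and $\delta=\delta_k$. We use the identity
$$\Phi(\lambda_k+\zeta)=\gamma_k+\zeta+\frac1\zeta-\zeta\sum_{j\ne k}\frac1{(\lambda_k-\lambda_j)(\lambda_k-\lambda_j+\zeta)}.\tag{7.1}$$

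### Part (a)

Let $S_k\le c_1/8$ and $r^2\ge2/c_1$. Smaller $r$ are covered by adjusting $C$.

First suppose $\delta\ge2r$. Then $S(\lambda_k\pm r)\le r^{-2}+4S_k\le c_1$. By (7.1), $|\Phi(\lambda_k\pm r)-\gamma_k|\le3r$. Separation at the two points $\lambda_k\pm r$ places $\tilde\lambda_k$ between their images. So Proposition 7(i) gives $|\tilde\lambda_k-\gamma_k|\le3r$ with probability at least $1-Ce^{-c_1r^2}$.

For general $\delta$, apply this to $A+2r\operatorname{sgn}(A-\lambda_k)$, where $\operatorname{sgn}0=0$. This modification decreases $S_k$. It moves $\tilde\lambda_k$ by at most $2r$, by Weyl's inequality, and it moves $\gamma_k$ by at most $2rS_k$. Hence
$$\mathbb P(|\tilde\lambda_k-\gamma_k|>7r)\le Ce^{-c_1r^2}.\tag{7.2}$$

For the eigenvector, return to $A$ and take $\omega=\lambda_k+ir$ and $z=\Phi(\omega)$. Then $S(\omega)\le1/2$, so $\eta\ge r/2$ and $K\ge r^2/2$. By (7.1), $|z-\gamma_k|\le3r$.

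The vector $x'=(A-\lambda_k)x$ satisfies $\|Mx'\|\le1$, so $\mu_{x'}^2\le r$. By (7.2), and (5.1) with $p=r^2$, with probability at least $1-Ce^{-cr^2}$,
$$|\langle x',v_k\rangle|^2\le\frac{|\tilde\lambda_k-z|^2}\eta\operatorname{Im}G_{x'x'}\lesssim r^2.$$
Rescaling $r$ proves (a).

### Part (b), upper bounds

These are trivial if $S_k>c_1/8$. Otherwise, let $X$ be $(A-\lambda_k)v_k$ multiplied by an independent random sign. By (a), viewed as a real vector, $X$ satisfies $\mathbb Ee^{\langle x,X\rangle}\le e^{\sigma^2\|x\|^2/2}$ for all $x$, with $\sigma\lesssim1$.

For any such vector and any matrix $R$, the inequality of [HKZ] gives
$$\mathbb P\big(\|RX\|>\sigma(\|R\|_F+\sqrt2\,r\|R\|)\big)\le e^{-r^2}.$$
Take $R=\sum_{j\ne k}(\lambda_j-\lambda_k)^{-1}u_ju_j^*$. Then $\|RX\|=\sin\angle(v_k,u)$, $\|R\|_F\asymp\sqrt{S_k}$ and $\|R\|=1/\delta\le\sqrt{S_k}$. This proves the tail bound. Integrating it gives the bound on the mean.

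### Part (b), lower bound

Let $c_2>0$ be small, and choose $y$ so that $\omega=\lambda_k+iy$ satisfies $S(\omega)=c_2$. Then $y^2\ge1/c_2$. At $z=\Phi(\omega)$ we have $\eta\ge y/2$ and $K\ge y^2/2\ge1$. So (1.1) gives
$$\|(G-M)_{xx'}\|_4\lesssim\|Mx\|\,\|Mx'\|.\tag{7.3}$$

Fix $j\ne k$ and put $x=u_j$. Let $G'$ be the resolvent with $\xi_e$ replaced by an independent copy $\xi_e'$. Then
$$\mathbb E[\xi_eG_{xu}]=-\tfrac12\mathbb E\big[(\xi_e-\xi_e')^2(GV_eG')_{xu}\big]=-\sigma_e^2(MV_eM)_{xu}+\mathrm{err}_e.$$
Expand $GV_eG'-MV_eM=(G-M)V_eG'+MV_e(G'-M)$ and use Hölder's inequality. With (7.3) and $\sum_a\|M\mathbf e_a\|^2=c_2$, this gives
$$\sum_e|\mathrm{err}_e|^2\lesssim\sum_{a,b}\Big(\|(G-M)_{xa}\|_4^2\|G_{bu}\|_4^2+|M_{xa}|^2\|(G-M)_{bu}\|_4^2\Big)\lesssim c_2\|Mx\|^2\|Mu\|^2.$$

For the main term, $|(MV_eM)_{xu}|=\|Mx\|\|Mu\|\,|(V_e)_{xu}|$. Expanding $xu^*+ux^*$ in the orthogonal basis $(V_e)$ shows that $\sum_e|(V_e)_{xu}|^2\gtrsim1$. All $\sigma_e$ are of order one. For small $c_2$, Bessel's inequality therefore gives
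$$\mathbb E|G_{u_ju}|^2\ge\sum_e\sigma_e^{-2}\big|\mathbb E[\xi_eG_{u_ju}]\big|^2\gtrsim\frac1{y^2|\lambda_j-\omega|^2}.$$

On the other hand, for every $i$,
$$\sum_{j\ne k}|G_{u_ju}|^2\le\big\|\big(G-(\tilde\lambda_i-z)^{-1}\big)u\big\|^2\le\frac4{\eta^2}\sin^2\angle(v_i,u).$$
The last step holds because the operator annihilates $v_i$ and has norm at most $2/\eta$. Combining the two displays,
$$\mathbb E\min_i\sin^2\angle(v_i,u)\gtrsim\sum_{j\ne k}|\lambda_j-\omega|^{-2}=c_2-y^{-2}.$$
If $y^2\ge2/c_2$, the right side is at least $c_2/2$. Otherwise $y\lesssim1$, and the sum is $\gtrsim\sum_{j\ne k}\min(1,(\lambda_j-\lambda_k)^{-2})\ge\min(1,S_k)$.

### Part (c)

By passing to subsequences, we may assume that $S_k$ converges in $[0,\infty]$.

**The case $\lim S_k<1$.** If $|\zeta|\to\infty$ and $|\zeta|/\delta\to0$, then $S(\lambda_k+\zeta)=S_k+o(1)$, and (7.1) gives
$$\Phi(\lambda_k+\zeta)=\gamma_k+(1-S_k)\zeta+O\big(|\zeta|^{-1}+|\zeta|^2/\delta\big).$$
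Apply Proposition 7(ii) at $\zeta=\pm\delta^{1/4}$ and $\zeta=\pm\delta^{3/4}$. With probability tending to one, $|\tilde\lambda_k-\gamma_k|\le2\delta^{1/4}$, and every other eigenvalue is at distance at least $\frac12(1-S_k)\delta^{3/4}$ from $\gamma_k$.

Take $z=\Phi(\lambda_k+i\sqrt\delta)$. Then $\operatorname{Re}z=\gamma_k+O(1)$, $\eta=(1-S_k+o(1))\sqrt\delta$ and $K\to\infty$. The spectral decomposition of $H$ gives
$$\eta\operatorname{Im}G_{uu}=|\langle u,v_k\rangle|^2+o(1)$$
in probability. By (1.1), the left side also equals $\eta\operatorname{Im}M_{uu}+o(1)$ in probability. Finally, $\eta\operatorname{Im}M_{uu}=\eta/y=1-S_k+o(1)$.

**The case $\lim S_k\ge1$.** On the line $z=E+i$ we have $K=y\ge1$. Also $\int\operatorname{Im}M_{uu}\,dE=\pi$. So (1.1) gives
$$\mathbb E\sum_i|\langle u,v_i\rangle|^4\lesssim\int_{\mathbb R}\mathbb E(\operatorname{Im}G_{uu})^2\,dE\lesssim\int_{\mathbb R}(\operatorname{Im}M_{uu})^2\,dE\le\pi\sup_E\frac1{|\lambda_k-\omega(E+i)|}.$$
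Where $|\lambda_k-\omega|\ge\sqrt\delta$, the last fraction is at most $\delta^{-1/2}$. Elsewhere $S(\omega)\ge S_k(1+\delta^{-1/2})^{-2}\ge1-o(1)$, and the fraction is at most $1/y=1-S(\omega)=o(1)$. Hence $\max_i|\langle u,v_i\rangle|\to0$ in probability. ∎
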